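\documentclass[12pt,reqno]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amssymb}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\def\C{{\mathbb{C}}}
\def\R{{\mathbb{R}}}
\def\Z{{\mathbb{Z}}}
\renewcommand{\H}{{\mathrm{H}}}
\def\K{{\mathrm{K}}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\vep}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sinc}{sinc}
\numberwithin{equation}{section}

\begin{document}
\sloppy

\title[Carleson measures and the large sieve in model spaces]{Carleson measures and the large sieve in model spaces: the range $0<p\le 1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe the Carleson measures of the model space $\K^p_\Theta$ for every inner function $\Theta$ in the upper half-plane and every $0<p\le1$. This solves Cohn's embedding problem in that range. For $p<1$ it suffices to test the embedding on products of $\lfloor 1/p\rfloor+1$ Cauchy kernels. For $p=1$ such a test is not enough, and the norm of the embedding is comparable to a density of Donoho--Logan type in which a supremum is replaced by an exponential mean.
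\end{abstract}

\maketitle

\section{Introduction}

In this paper we compute, up to constant factors, the norm of the embedding of a model space $\K^p_\Theta$ into $L^p(\mu)$ for $0<p\le1$. The inner function and the measure are arbitrary. The answer takes one form for $p<1$ and another for $p=1$, where it is a necessary and sufficient version of the large sieve inequality of Donoho and Logan.

We begin with that inequality. For a measure $\mu$ on $\R$, put $D_\mu(\delta)=\sup_x\mu([x,x+\delta])/\delta$. If $f\in L^1(\R)$ has its spectrum in $[-c,c]$ and $c\delta<2\pi$, then, by \cite{DL},
$$
\int_\R|f|\ud\mu\le\frac{D_\mu(\delta)}{\sinc(c\delta/2)}\int_\R|f|\ud x .
$$
The exponent $1$ is the one that governs exact recovery. When the constant for $\mu=\one_T\ud x$ is less than $1/2$, minimization of the $L^1$ norm removes any integrable noise supported on $T$.

Now let $\Theta$ be an inner function in the upper half-plane $\C^+$. For $p\ge1$ the model space is $\K^p_\Theta=\H^p\cap\Theta\overline{\H^p}$. For $p<1$ we define $\K^p_\Theta$, as in \cite{Al}, to be the closure of $\K^2_\Theta\cap\H^p$ in $\H^p$. The choice $\Theta(z)=e^{2icz}$ gives the band-limited functions, up to a modulation. For a locally finite measure $\mu\ge0$ on $\C^+\cup\R$, let $C_p(\Theta,\mu)$ be the least constant in
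$$
\int|f|^p\ud\mu\le C\int_\R|f|^p\ud x,\qquad f\in\K^p_\Theta .
$$
At a real point, $|f(x)|$ stands for $\liminf_{t\downarrow0}|f(x+it)|$. The convention is immaterial, since our upper bounds hold for the maximal function $f^*(z)=\sup_{t>0}|f(z+it)|$.

Baranov, Jaming, Kellay and Speckbacher \cite{BJKS} showed that $C_p(\Theta,\mu)\le(1+\delta\|\Theta'\|_\infty)^pD_\mu(\delta)$ for $p\ge1$, and proved a related bound for one-component inner functions. Behind such estimates lies the problem, posed by Cohn \cite{Co1} in 1982, of describing all measures with $C_p(\Theta,\mu)<\infty$. Write $D(x,r)$ for the open disc with centre $x\in\R$ and radius $r$. The condition of Volberg and Treil \cite{VT},
\begin{equation}\label{eq:VT}
\mu(D(x,r))\le Cr\quad\text{whenever $D(x,r)$ meets $\{|\Theta|<1/2\}$},
\end{equation}
is sufficient, and for one-component $\Theta$ it is also necessary \cite{Co1,VT,Al}. Further sufficient conditions come from Bernstein inequalities \cite{Ba}. Aleksandrov \cite{Al} treated a special class of Blaschke products and found that the answer may depend on $p$ very irregularly. For $p=2$, Nazarov and Volberg \cite{NV} showed that testing on reproducing kernels is not enough, and a criterion in terms of two-weight Cauchy transforms was obtained in \cite{LSSUW}. The case $p=1$ is tied to bounded symbols of truncated Toeplitz operators \cite{BBK}. It does not reduce to $p=2$: by recent work of Looi \cite{Lo} and Ma \cite{Ma}, the two classes of measures coincide for $\Theta^2$ only if $\Theta$ is one-component. To our knowledge, no geometric description valid for all inner functions has been published for any $p\le1$.

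To state the results, fix $0<p\le1$, put
$$
m=\lfloor1/p\rfloor,
$$
and fix any number $L\ge3(m+1)^2$. The constants implied by $\lesssim$ and $\asymp$ depend only on $p$ and $L$. Let $\lambda_n$ be the zeros of $\Theta$, let $S$ be its zero-free inner factor, and put
$$
b_\lambda(z)=\frac{z-\lambda}{z-\bar\lambda},\qquad
U_\Theta(w)=\frac12\sum_n\bigl(1-|b_{\lambda_n}(w)|^2\bigr)+\log\frac1{|S(w)|}.
$$
Call $w\in\C^+$ \emph{deep} if $U_\Theta(w)\ge L$. Let $Z$ consist of the zeros of $\Theta$, with their multiplicities, and of the deep points, each with infinite multiplicity. In a \emph{tuple} or \emph{pair in $Z$}, a point may be repeated as often as its multiplicity allows. If $\Theta$ is a finite product of interpolating Blaschke products and $L$ is large, then $Z$ is just the zero sequence. For $W=(w_0,\dots,w_m)$ put
$$
g_W(z)=\prod_{j=0}^m\frac1{z-\bar w_j}.
$$

\begin{theorem}\label{th:A}
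Let $0<p<1$. For every inner function $\Theta$ and every measure $\mu$,
\begin{equation}\label{eq:A}
C_p(\Theta,\mu)\asymp\sup_W\frac1{\|g_W\|_p^p}\int|g_W|^p\ud\mu,
\end{equation}
where $W$ runs over the $(m+1)$-tuples in $Z$. Moreover, for each $f\in\K^p_\Theta$ there are such tuples $W_j$ and numbers $c_j\ge0$ with
\begin{equation}\label{eq:maj}
|f|^p\le\sum_jc_j|g_{W_j}|^p\quad\text{in }\C^+,\qquad\sum_jc_j\|g_{W_j}\|_p^p\lesssim\|f\|_p^p .
\end{equation}
\end{theorem}

The norms $\|g_W\|_p$ are computed in Lemma \ref{lem:norm}, so the criterion is explicit. A logarithm enters exactly when $1/p$ is an integer.

Theorem \ref{th:A} is false for $p=1$, see Remark \ref{rem:fail}. In that case we measure the amount by which the density of $\mu$ exceeds a level $K$ on the way from one point of $Z$ to another:
$$
E_K(w,w')=\sum_{v=w,w'}\int_{\im v}^\infty\Bigl(\frac{\mu(D(\re v,r))}{Kr}-1\Bigr)_+\min\Bigl(1,\frac{|w-\bar w'|}r\Bigr)\frac{\ud r}r .
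$$
Put $I_w=(\re w-\im w,\re w+\im w)$. Let $\mathcal D_\Theta(\mu)$ be the infimum of those $K>0$ for which every disc $D=D(x,r)$ satisfies
\begin{equation}\label{eq:crit}
\iint_{\R^2}\ \sup_{(w,w')}\bigl(e^{E_K(w,w')}-1\bigr)\one_{I_w}(s)\one_{I_{w'}}(t)\ud s\ud t\le r^2,
\end{equation}
the supremum being over the pairs in $Z\cap D$.

\begin{theorem}\label{th:B}
For every inner function $\Theta$ and every measure $\mu$,
$$
C_1(\Theta,\mu)\asymp\mathcal D_\Theta(\mu).
$$
\end{theorem}

Condition \eqref{eq:VT} makes the excess $E_K$ vanish on $Z$ for some $K$. By Theorem \ref{th:B}, the embedding holds precisely when the excess is exponentially integrable. In contrast with the case $p=2$, no singular integral appears in the criterion.

Several of our tools are classical. The representation of a model space function as a Cauchy integral over a Carleson contour goes back to Cohn \cite{Co2}. Lemma \ref{lem:bmo} is a form of the trace theorems for BMO of Garnett \cite{Ga1} and Sundberg \cite{Su}, and we prove it by the method of Garnett and Jones \cite{GJ1,GJ2}. The new steps are the majorant \eqref{eq:maj}, a splitting of scales according to the density of $\mu$, and a random construction that removes the cancellation from the Cauchy kernel. We do not treat $p>1$, and we make no attempt at good numerical constants.

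Section \ref{Sec:2} contains three lemmas that do not involve $\Theta$. In Section \ref{Sec:3} we show that the points of $Z$ behave like poles of the elements of $\K^p_\Theta$. Theorems \ref{th:A} and \ref{th:B} are proved in Sections \ref{Sec:4} and \ref{Sec:5}. In Section \ref{Sec:6} we determine, for $p<1$, the inner functions for which \eqref{eq:VT} is necessary.

\section{Preliminary lemmas}\label{Sec:2}

Unless we say otherwise, discs are centred on $\R$. We write $Ph$ for the Poisson integral of $h$ and $A$ for area measure. The quantity $|w-\bar w'|$ satisfies the triangle inequality on $\C^+$. The \emph{size} of a set or tuple $Y$ is
$$
s(Y)=\sup\{|w-\bar w'|:\ w,w'\in Y\},
$$
where $w=w'$ is allowed. For an $(m+1)$-tuple $W$, let $s'(W)$ be the least size of an $m$-subtuple.

\begin{lemma}\label{lem:norm}
With $s=s(W)$ and $s'=s'(W)$,
$$
\|g_W\|_p^p\asymp s^{1-(m+1)p}\quad\text{if }mp<1,\qquad
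\|g_W\|_p^p\asymp s^{-p}\log(es/s')\quad\text{if }mp=1 .
$$
For $x\in\R$, $r>0$ and $\im z\ge0$,
\begin{equation}\label{eq:decay}
|g_W(z)|\gtrsim|g_W(x+ir)|\Bigl(\frac r{r+|z-x|}\Bigr)^{m+1}.
\end{equation}
\end{lemma}

\begin{proof}
Let $t\in\R$ and $u=\min_j|t-\re w_j|$. The numbers $|t-w_j|$ are all at least $u$. The largest is at least $s/2$ and the second largest is at least $s'/2$. Hence $|g_W(t)|\lesssim u^{1-m}(u+s')^{-1}(u+s)^{-1}$. On the other hand, if $w$ belongs to an $m$-subtuple of size $s'$ and $u=|t-\re w|$, then $|g_W(t)|\ge(u+s')^{-m}(u+s)^{-1}$. Integration gives the first assertion. The second follows from $|z-\bar w_j|\le|z-x|+r+|x+ir-\bar w_j|$ and $|x+ir-\bar w_j|\ge r$.
\end{proof}

For $f\in\H^p$ put $f^\sharp=(M|f|^q)^{1/q}$, where $q=2p/3$ and $M$ is the Hardy--Littlewood maximal operator. Then $\|f^\sharp\|_p\lesssim\|f\|_p$.

\begin{lemma}\label{lem:area}
If $f\in\H^p$ and $D=D(x,r)$, then
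$\displaystyle\frac1{r^2}\int_{D\cap\C^+}|f|^p\ud A\lesssim\inf_{D\cap\R}(f^\sharp)^p$.
\end{lemma}

\begin{proof}
Let $u=P(|f|^q)$, so that $|f|^p\le u^{3/2}$. Fix $t\in D\cap\R$ and $0<y<r$. The semigroup property of the Poisson kernel gives $\int_{x-r}^{x+r}u(s+iy)\ud s\lesssim r\,u(t+iy+ir)\le rf^\sharp(t)^q$. Harnack's inequality gives $u(s+iy)\lesssim(r/y)f^\sharp(t)^q$ for $|s-x|<r$. Thus $\int_{x-r}^{x+r}u^{3/2}(s+iy)\ud s\lesssim r(r/y)^{1/2}f^\sharp(t)^p$, and we integrate in $y$.
\end{proof}

\begin{lemma}\label{lem:bmo}
Let $b$ be a bounded real function on a set $Y\subset\C^+$. Suppose that for every disc $D=D(x,r)$,
$$
\iint\sup_{w,w'\in Y\cap D}e^{b(w)-b(w')}\one_{I_w}(s)\one_{I_{w'}}(t)\ud s\ud t\le C_0r^2 .
$$
Then there is $h\in L^\infty(\R)$ with $\|h\|_{\mathrm{BMO}}\le C$ and $|Ph-b|\le C$ on $Y$, where $C$ depends only on $C_0$.
\end{lemma}

\begin{proof}
Suppose first that $Y$ is finite. Consider the dyadic grid translated by $\tau$. Let $J_w\subset I_w$ be the grid interval containing $\re w$ with $\im w/2\le|J_w|<\im w$. For a grid interval $I$ define $p_I$ and $n_I$ by
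$$
e^{p_I}=\frac1{|I|}\int\max_{J_w\subset I}e^{b(w)}\one_{J_w},\qquad
e^{-n_I}=\frac1{|I|}\int\max_{J_w\subset I}e^{-b(w)}\one_{J_w},
$$
an empty maximum being $0$. By hypothesis, $p_I\le n_I+C_1$ for some $C_1\ge0$. Choose $N$, independent of $\tau$, such that $2^N>\im w$ on $Y$ and $p_I\le0\le n_I$ whenever $|I|=2^N$.

We select intervals $I$ and numbers $t_I$ with $p_I-C_1\le t_I\le n_I+C_1$. We start from the intervals of length $2^N$, with $t_I=0$. Put $\lambda=C_1+2$. The successors of a selected $I$ are the maximal $J\subset I$ such that $p_J>t_I+\lambda$ or $n_J<t_I-\lambda$. We set $t_J=p_J$ in the first case and $t_J=n_J$ otherwise. The successors have total length at most $2e^{-2}|I|<|I|/2$. Comparing $J$ with its dyadic parent, we see that $\beta_J=t_J-t_I$ satisfies $|\beta_J|\le\lambda+\log2$.

Let $h_\tau=\sum\beta_J\one_J$, and let $h_\tau^r$ be the part of this finite sum where $|J|\ge r$. If $I$ is the smallest selected interval containing $J_w$, then
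$$
t_I-\lambda\le n_{J_w}\le b(w)\le p_{J_w}\le t_I+\lambda,\qquad t_I=h_\tau^{\im w/2}(\re w).
$$
Let $h$ and $h^r$ be the averages of $h_\tau$ and $h^r_\tau$ over $\tau\in[0,2^N]$. If $|t-x|<r$ and $j\le N$, the grid of step $2^j$ separates $t$ from $x$ with probability at most $r2^{-j}$. Hence $|h^r(t)-h^r(x)|\le C$. The selected intervals shorter than $r$ that meet $(x-r,x+r)$ have total length at most $8r$. It follows that
$$
\int_{x-r}^{x+r}|h(t)-h^r(x)|\ud t\le Cr\qquad(x\in\R,\ r>0).
$$
So $\|h\|_{\mathrm{BMO}}\le C$, and $P(|h-b(w)|)(w)\le C$ for $w\in Y$. Both bounds survive the truncation of $h$ at the levels $\pm\sup|b|$. The case of infinite $Y$ now follows by weak-$*$ compactness in $L^\infty$.
\end{proof}

\section{Test functions and continuation in model spaces}\label{Sec:3}

\subsection{Basic facts}
If $f\in\K^p_\Theta$ with $p\ge1$, then $\tilde f=\Theta\bar f$ belongs to $\H^p$, and $\tilde f^\sharp=f^\sharp$. Put
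$$
F(z)=f(z),\qquad F(\bar z)=\overline{\tilde f(z)/\Theta(z)}\qquad(z\in\C^+).
$$
In the lower half-plane $F$ is meromorphic. Its poles lie among the $\bar\lambda_n$, with at most the same multiplicities. For $f\in\K^2_\Theta$, the function $F$ is analytic at each real point near which $|\Theta|$ is bounded below \cite{Ni}. We write $\bar Z$ for the reflection of $Z$ in the real axis.

Since $U_\Theta\le\log(1/|\Theta|)$, we have $|\Theta|\le e^{-L}$ on $Z$. In the other direction, $\log(1/t)\le C_\vep(1-t^2)$ for $\vep\le t\le1$. Therefore
\begin{equation}\label{eq:lower}
|\Theta(w)|\ge c(\vep,L)>0\quad\text{if $w$ is not deep and $|b_{\lambda_n}(w)|\ge\vep$ for all $n$}.
\end{equation}
One may take $c(1/10,L)=e^{-5L}$.

If $Z$ has at most $m$ points, then $\Theta$ is a Blaschke product of degree at most $m$ and $\K^p_\Theta=\{0\}$. Both theorems are then trivial. From now on we assume that $Z$ has at least $m+1$ points. Points of $Z$ are always counted with multiplicity.

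\subsection{The points of $Z$ as poles}

\begin{lemma}\label{lem:test}
For every $(m+1)$-tuple $W$ in $Z$ there is $f\in\K^2_\Theta\cap\H^p$ with $|f|\asymp|g_W|$ in $\C^+$. Hence $\int|g_W|^p\ud\mu\lesssim C_p(\Theta,\mu)\|g_W\|_p^p$.
\end{lemma}

\begin{proof}
We first factor $\Theta=\theta_0\cdots\theta_m$ into inner functions with $|\theta_j(w_j)|\le1/2$. If $w_j$ is not deep, it is a zero, and we give the factor $b_{w_j}$ to $\theta_j$. We give $S^{1/(m+1)}$ to every $\theta_j$, and we distribute the remaining Blaschke factors independently and uniformly at random. Each of them contributes at most $1/2$ to $U_\Theta$. So for deep $w_j$ the variable $X_j=U_{\theta_j}(w_j)$ has mean at least $L/(m+1)-1/2>2(m+1)$, and its variance is at most half its mean. By Chebyshev's inequality, $X_j<1$ has probability less than $1/(m+1)$. Hence the required factorization exists. Now take
$$
f=\prod_{j=0}^m\frac{1-\overline{\theta_j(w_j)}\,\theta_j}{z-\bar w_j},\qquad\text{for which}\qquad
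\Theta\bar f=\prod_{j=0}^m\frac{\theta_j-\theta_j(w_j)}{z-w_j}\in\H^2 .
$$
We have $f\in\H^p$ because $(m+1)p>1$.
\end{proof}

\begin{lemma}\label{lem:free}
Let $f\in\K^2_\Theta\cap\H^p$, $D=D(x,r)$ and $0<\vep\le1$. If $\zeta\in D$ and $\dist(\zeta,\bar Z)\ge\vep r$, then $F$ is analytic at $\zeta$ and $|F(\zeta)|\le C_\vep\inf_{D\cap\R}f^\sharp$.
\end{lemma}

\begin{proof}
Let $B=\{z:|z-\zeta|<\vep r/2\}$. If $w\in\C^+$ and $\bar w\in B$, then $w$ is not deep and $|b_{\lambda_n}(w)|\ge\vep/9$ for all $n$. By \eqref{eq:lower}, $F$ is analytic in $B$ and $|F(\bar w)|\le C_\vep|\tilde f(w)|$ for such $w$. Apply the mean value inequality to $|F|^p$ on $B$, and Lemma \ref{lem:area} to $f$ and $\tilde f$ on $D(x,2r)$.
\end{proof}

\section{Proof of Theorem \ref{th:A} by means of majorants}\label{Sec:4}

Lemma \ref{lem:test} gives the lower bound in \eqref{eq:A}. Since $|g_W(z+it)|\le|g_W(z)|$ for $t>0$, the upper bound follows from \eqref{eq:maj}, even for $f^*$. Every $f\in\K^p_\Theta$ is a sum $\sum f_n$ with $f_n\in\K^2_\Theta\cap\H^p$ and $\sum\|f_n\|_p^p\le2\|f\|_p^p$. So it suffices to prove \eqref{eq:maj} for a fixed $f\in\K^2_\Theta\cap\H^p$.

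A \emph{test function} is a constant multiple $g$ of some $g_W$ with $W$ in $Z$, and its \emph{cost} is $\|g\|_p^p$. Let $k\ge1$ be the largest integer with $kp<1$. We call $p$ \emph{critical} if $mp=1$. In that case $m\ge2$ and $k=m-1$. Otherwise $k=m$.

\subsection{Clusters}
A \emph{cluster} is a nonempty bounded subset $Y$ of $Z$, with all its multiplicities, such that
$$
R_Y:=\inf\{|w-\bar w'|:\ w\in Y,\ w'\in Z\setminus Y\}\ge1000\,s_Y,\qquad s_Y:=s(Y).
$$
The value $R_Y=\infty$ is allowed. A cluster is \emph{small} if it has at most $k$ points, and \emph{large} otherwise. Let $x_Y$ be the real part of some point of $Y$, and put
$$
\ell_Y=\log(R_Y/s_Y),\qquad N_Y=\{t\in\R:\ 2s_Y<|t-x_Y|<R_Y/3\}.
$$

\begin{lemma}\label{lem:cl}
\begin{enumerate}
\item Any two clusters are nested or disjoint, and the sets $N_Y$ are pairwise disjoint.
\item Suppose that $D(x,r)$ meets $Z$ and that $D(x,10^{4k}r)$ contains at most $k$ points of $Z$. Then $D(x,r)\subset D(x_Y,R_Y/10)$ for some maximal small cluster $Y$.
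\end{enumerate}
\end{lemma}

\begin{proof}
If $Y$ and $Y'$ meet without being nested, then $R_Y\le s_{Y'}$ and $R_{Y'}\le s_Y$, which is impossible. If $Y\subsetneq Y'$, then $R_Y\le s_{Y'}$, so that
\begin{equation}\label{eq:nest}
D(x_Y,R_Y/3)\subset D(x_{Y'},2s_{Y'}).
\end{equation}
If they are disjoint, then $|x_Y-x_{Y'}|\ge0.99\max(R_Y,R_{Y'})$. This proves (1). In (2), one of the $k$ annuli $10^{4j}r\le|z-x|<10^{4j+4}r$, $0\le j<k$, misses $Z$. The points of $Z$ that it surrounds form a small cluster with the stated inclusion. By \eqref{eq:nest} we may pass to a maximal one.
\end{proof}

Put $\alpha_Y=\int_{N_Y}(f^\sharp)^p$. Let $\alpha^*_Y$ be the sum of $\alpha_Y$ and of the $\alpha_X$ over the maximal proper subclusters $X$ of $Y$. By Lemma \ref{lem:cl},
\begin{equation}\label{eq:sum}
\sum_Y\alpha_Y^*\le2\sum_Y\alpha_Y\lesssim\|f\|_p^p .
\end{equation}
Let $M_Y(\rho)$ be the maximum of $|F|$ on the circle $|\zeta-x_Y|=\rho$. Lemma \ref{lem:free} gives $M_Y(\rho)\lesssim f^\sharp(x_Y+\rho)$ for $2s_Y<\rho<R_Y/3$. Hence
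\begin{equation}\label{eq:neck}
\int_{2s_Y}^{R_Y/3}M_Y(\rho)^p\ud\rho\lesssim\alpha_Y .
\end{equation}
Suppose that $p$ is critical, $Y$ is large and $R_Y<\infty$. Form a tuple $W$ from an $m$-tuple in $Y$ of size at least $s_Y/2$ and one point of $Z\setminus Y$ in $D(x_Y,2R_Y)$. By Lemma \ref{lem:norm}, the test function $h_Y=R_Yg_W$ satisfies
\begin{equation}\label{eq:hY}
\|h_Y\|_p^p\lesssim\ell_Y,\qquad|h_Y(z)|\gtrsim(s_Y+|z-x_Y|)^{-m}\quad\text{for }|z-x_Y|\lesssim R_Y .
\end{equation}

\subsection{Branching discs}
Let $\kappa=10^{-4k-3}$. A disc $D=D(x,r)$ is \emph{branching} if it contains at least $k+1$ points of $Z$ and $s(Z\cap D)\ge\kappa r$. Put
\begin{gather*}
M(D)=\sup\{|F(\zeta)|:\ \zeta\in D,\ \dist(\zeta,\bar Z)\ge\kappa r\},\\
\gamma(D)=\sup_W\frac{r|g_W(x+ir)|^p}{\|g_W\|_p^p},\qquad c(D)=\frac{rM(D)^p}{\gamma(D)} .
\end{gather*}
Thus some test function of cost at most $2c(D)$ has modulus $M(D)$ at $x+ir$. The usual pointwise bound in $\H^p$ gives $\gamma(D)\lesssim1$. By \eqref{eq:decay}, $\gamma$ takes comparable values on discs of comparable radii whose centres are $O(r)$ apart.

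\begin{lemma}\label{lem:br}
There is $\eta=\eta(p)>0$ with the following property. If $D=D(x,r)$ is branching and $\gamma(D)<\eta$, then there is a large cluster $Y=Y(D)$ such that
$$
s_Y\asymp r,\qquad|x_Y-x|\lesssim r,\qquad c(D)\lesssim\alpha_Y^* .
$$
\end{lemma}

\begin{proof}
We may assume that $D=D(0,1)$. If $p$ is not critical, $D$ contains an $(m+1)$-tuple of size at least $\kappa/2$. Then $\gamma(D)\gtrsim1$ by Lemma \ref{lem:norm}, and there is nothing to prove.

Let $p$ be critical. Take $\vep>0$ small in terms of $\kappa$, and put $Y=Z\cap D(0,1/\vep)$. By Lemma \ref{lem:norm} we can choose $\eta$ so that $\gamma(D)<\eta$ forces $s'(W)\le\vep$ for every $(m+1)$-tuple $W$ in $Y$.

Fix an $m$-tuple $V$ in $Z\cap D$ with $s(V)\ge\kappa/2$. For each remaining point $w$ of $Y$ there is then an entry $v$ of $V$ whose replacement by $w$ gives a tuple of size at most $\vep$. For each $v$ that occurs, let $X_v$ consist of all the corresponding $w$ and of the $m-1$ entries of $V$ other than $v$. Then $s(X_v)\le2\vep$. Since $s(V)\ge\kappa/2$, we have $|v-\bar u|\ge\kappa/5$ for all $u\in X_v$. If two entries $v,v'$ occur, then $v\in X_{v'}$, so $X_v$ and $X_{v'}$ are disjoint and $m=2$. There are therefore three possibilities:
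$$
Y=V,\qquad Y=X_v\cup\{v\}\ \text{with $v$ simple},\qquad Y=X_v\cup X_{v'} .
$$
In each case $Y\subset D(0,2)$ is a large cluster with $\kappa\le s_Y\le4$. Each $X=X_v$ is a large cluster with $\kappa/6\le R_X\le4$, and it is a maximal proper subcluster of $Y$.

Let $\psi(z)=\prod_{v\in V}(z-\bar v)$. Take radii $10<\rho_Y<R_Y/3$ and $2s_X<\rho_X<\kappa/100$. The function $F\psi$ is analytic in $D(x_Y,\rho_Y)$ outside the discs $D(x_X,\rho_X)$. We have $|\psi|\lesssim\rho_Y^m$ on the outer circle and $|\psi|\lesssim\rho_X^{m-1}$ on each inner one. If $\zeta\in D$ and $\dist(\zeta,\bar Z)\ge\kappa$, then $|\psi(\zeta)|\ge\kappa^m$, and Cauchy's formula yields
$$
|F(\zeta)|\lesssim\rho_Y^mM_Y(\rho_Y)+\sum_X\rho_X^mM_X(\rho_X).
$$
The admissible ranges of the radii have logarithmic lengths comparable to $\ell_Y$ and $\ell_X$. Using $mp=1$ and \eqref{eq:neck}, we take the infimum over the radii and get
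$$
M(D)^p\lesssim\frac{\alpha_Y}{\ell_Y}+\sum_X\frac{\alpha_X}{\ell_X}.
$$
The first term is zero if $R_Y=\infty$. Finally, \eqref{eq:hY} at $z=i$ shows that $\gamma(D)\gtrsim1/\ell_Y$ and $\gamma(D)\gtrsim1/\ell_X$. Hence $c(D)\lesssim\alpha_Y^*$.
\end{proof}

Let $\mathcal Y$ be the family of all large clusters and all maximal small clusters. For $Y\in\mathcal Y$ put
$$
D_Y^-=D(x_Y,10s_Y)\ \text{ if $Y$ is large},\qquad D_Y^+=D(x_Y,2\cdot10^{4k}R_Y)\ \text{ if }R_Y<\infty .
$$
These discs are branching. For small $Y$ this follows from maximality and Lemma \ref{lem:cl}(2), applied to $D(x_Y,2R_Y)$. We also have $M_Y(5s_Y)\le M(D_Y^-)$ and $M_Y(R_Y/5)\le M(D_Y^+)$. We claim that
\begin{equation}\label{eq:ends}
\sum_{Y\in\mathcal Y}\bigl(c(D_Y^-)+c(D_Y^+)\bigr)\lesssim\|f\|_p^p,
\end{equation}
where undefined terms are omitted. Indeed, the length of $N_Y\cap D_Y^\pm$ is comparable to the radius of $D_Y^\pm$. If $\gamma(D_Y^\pm)\ge\eta$, Lemma \ref{lem:free} therefore gives $c(D_Y^\pm)\lesssim\alpha_Y$. Otherwise $c(D_Y^\pm)\lesssim\alpha^*_{Y'}$ with $Y'=Y(D_Y^\pm)$. A given $Y'$ arises in this way a bounded number of times, because the corresponding sets $N_Y$ are disjoint and each occupies a fixed proportion of the interval $|t-x_{Y'}|\le Cs_{Y'}$. Now \eqref{eq:ends} follows from \eqref{eq:sum}.

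\begin{lemma}\label{lem:ex}
Let $Y\in\mathcal Y$, $R=R_Y<\infty$ and $n=\min(k,\#Y)$. There are an $n$-tuple $V$ in $Y$ and a test function $g$ of cost $\lesssim c(D_Y^+)$ such that
$$
|g(z)|\gtrsim M(D_Y^+)\prod_{v\in V}\frac R{|z-\bar v|},\qquad z\in D(x_Y,R/3)\cap\C^+ .
$$
\end{lemma}

\begin{proof}
Write $M=M(D_Y^+)$. Choose a multiple $g$ of some $g_W$ with cost $\lesssim c(D_Y^+)$ and $|g(x_Y+iR)|=M$. Let $V$ consist of the entries of $W$ that lie in $Y$. On the closed upper half of $D(x_Y,R/3)$,
\begin{equation}\label{eq:loc}
|g(z)|\asymp M\prod_{v\in V}\frac R{|z-\bar v|}.
\end{equation}
If $V$ has at least $n$ entries, we are done. Otherwise we replace an entry $w\notin Y$ of $W$ by an unused point $v$ of $Y$, multiplying $g$ by
$$
\frac R{|w-x_Y|}\cdot\frac{z-\bar w}{z-\bar v}.
$$
This factor is bounded outside $D(x_Y,R/3)$, and \eqref{eq:loc} holds for the new $g$ and $V$. We repeat the step until $V$ has $n$ entries. Since $np<1$, the integral of $|g|^p$ over $|t-x_Y|<R/3$ is then $\lesssim RM^p\lesssim c(D_Y^+)$.
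\end{proof}

\subsection{Construction of the majorant}
Let $z=x+iy\in\C^+$ and $d=\dist(z,\bar Z)\ge y$. The disc $D(x,2d)$ contains $z$ and meets $Z$. Put $D_z=D(x,2\cdot10^{4k}d)$. We distinguish four cases. In each of them we bound $|f(z)|$ by members of a family of test functions that does not depend on $z$ and has total cost $\lesssim\|f\|_p^p$.

\smallskip
\noindent{\bf Case 1.} \emph{$D_z$ contains at most $k$ points of $Z$.} By Lemma \ref{lem:cl}, $z\in D(x_Y,R_Y/10)$ for a small $Y\in\mathcal Y$. Here $R_Y<\infty$, since $Z$ has more than $k$ points. The maximum principle for $F(\zeta)\prod_{v\in Y}(\zeta-\bar v)$ gives
$$
|f(z)|\lesssim M(D_Y^+)\prod_{v\in Y}\frac{R_Y}{|z-\bar v|}.
$$
We use the test functions of Lemma \ref{lem:ex}. Their total cost is bounded by \eqref{eq:ends}.

\smallskip
\noindent{\bf Case 2.} \emph{$D_z$ contains more than $k$ points and is not branching.} Then $Y=Z\cap D_z$ has size less than $d/100$. It is a large cluster, and $10s_Y<|z-x_Y|<R_Y/10$. Expand $F(\zeta)=\sum_{j\in\Z}a_j(\zeta-x_Y)^{-j}$ in the annulus $2s_Y<|\zeta-x_Y|<R_Y/3$. We use $|a_j|\le\rho^jM_Y(\rho)$ with $\rho=5s_Y$ for $j>m$ and with $\rho=R_Y/5$ for $j\le k$. This gives
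$$
|f(z)|\lesssim M(D_Y^-)\Bigl(\frac{s_Y}{|z-x_Y|}\Bigr)^{m+1}+\frac{|a_m|}{|z-x_Y|^m}+M(D_Y^+)\Bigl(\frac{R_Y}{|z-x_Y|}\Bigr)^k,
$$
where the middle term is present only for critical $p$. If $R_Y=\infty$, then \eqref{eq:neck} forces $a_j=0$ for $j\le m$, and only the first term remains.

By \eqref{eq:decay}, the first term is bounded by a test function of cost $\lesssim c(D_Y^-)$. The third is covered by Lemma \ref{lem:ex}. The middle term is $\lesssim|a_mh_Y(z)|$, and the cost of $a_mh_Y$ is $\lesssim|a_m|^p\ell_Y\lesssim\alpha_Y$ by \eqref{eq:hY} and \eqref{eq:neck}. The total cost is bounded by \eqref{eq:sum} and \eqref{eq:ends}.

\smallskip
\noindent{\bf Case 3.} \emph{$D_z$ is branching and $\gamma(D_z)<\eta$.} With $Y=Y(D_z)$, Lemma \ref{lem:br} gives
$$
|f(z)|^p\le M(D_z)^p\lesssim\alpha_Y^*\gamma(D_Y^-)/s_Y,\qquad|z-x_Y|\lesssim s_Y .
$$
By \eqref{eq:decay}, one test function of cost $\lesssim\alpha_Y^*$ serves for all $z$ with the same $Y$.

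\smallskip
\noindent{\bf Case 4.} \emph{$D_z$ is branching and $\gamma(D_z)\ge\eta$.} By Lemma \ref{lem:free}, $|f(z)|\lesssim\inf_{D_z\cap\R}f^\sharp$. For $j\in\Z$ consider all discs $D$ with $\gamma(D)\ge\eta$ and $D\cap\R\subset\{f^\sharp>2^j\}$. Their radii are bounded. By Vitali's lemma they are covered by the fivefold dilates of a disjoint subfamily. To each $D(x',r)$ in this subfamily we attach a test function of cost $\lesssim2^{jp}r$ whose modulus is at least $2^j$ on $D(x',5r)\cap\C^+$. One of these functions dominates $|f(z)|$ up to a constant, and their total cost is
$$
\lesssim\sum_j2^{jp}\,|\{f^\sharp>2^j\}|\lesssim\|f\|_p^p .
$$

The four families together give \eqref{eq:maj}, and Theorem \ref{th:A} is proved.\hfill$\Box$

\begin{remark}
Let $p<1$ and $p\le q<\infty$. By \eqref{eq:maj} and Minkowski's inequality in $L^{q/p}(\mu)$, the norm of the embedding $\K^p_\Theta\hookrightarrow L^q(\mu)$ is comparable to $\sup_W\|g_W\|_{L^q(\mu)}/\|g_W\|_p$.
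\end{remark}

\section{The large sieve for $p=1$ and the proof of Theorem \ref{th:B}}\label{Sec:5}

In this section $p=m=1$. Both sides in Theorem \ref{th:B} are homogeneous in $\mu$. Put $\hat\mu(w)=\int\im w\,|z-\bar w|^{-2}\ud\mu(z)$. By Fubini's theorem,
\begin{equation}\label{eq:close}
KE_K(w,w')\lesssim\hat\mu(w)\lesssim K\bigl(1+E_K(w,w')\bigr)\qquad\text{if }|b_w(w')|\le1/2 .
\end{equation}

\subsection{The upper bound}
Assume \eqref{eq:crit} with $K=1$, and let $f\in\K^1_\Theta$. We show that $\int f^*\ud\mu\lesssim\|f\|_1$. Restricting $\mu$ or translating it upwards does not increase any $\mu(D(x,r))$. By monotone convergence we may thus assume that $\mu$ has compact support in $\C^+$.

Call $\lambda\in Z$ \emph{solitary} if there is no pair $(\lambda,\lambda')$ in $Z$ with $|b_\lambda(\lambda')|\le1/2$. A solitary point is a simple zero of $\Theta$. If such a pair exists, then \eqref{eq:crit} gives $E_1(\lambda,\lambda')\lesssim1$. So, by \eqref{eq:close},
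\begin{equation}\label{eq:nonsol}
\hat\mu(\lambda)\lesssim1\qquad\text{if $\lambda\in Z$ is not solitary}.
\end{equation}

\smallskip
\noindent{\bf Step 1.} \emph{An extension of $f$.} We use Carleson's construction in the form of \cite[Theorem VIII.5.1]{Ga2}. For $0<\delta<1$ there are $\vep,C>0$, depending only on $\delta$, and a smooth function $\chi:\C^+\to[0,1]$ such that $\chi=1$ where $|\Theta|\ge\delta$, $\chi=0$ where $|\Theta|<\vep$, and $\int|h||\nabla\chi|\ud A\le C\|h\|_1$ for $h\in\H^1$. Take $\delta=e^{-5L}$. By \eqref{eq:lower}, if $\chi(w)\ne1$, then $w$ is deep or $|b_\lambda(w)|<1/10$ for some zero $\lambda$.

Let $\Phi_0=f$ in $\C^+$ and $\Phi_0(\bar w)=\chi(w)F(\bar w)$ for $w\in\C^+$. Then $|\Phi_0(\bar w)|\lesssim|\tilde f(w)|$, and $\Phi_0(\cdot\pm iy)\to f$ in $L^1(\R)$ as $y\to0$. Hence the distribution $\bar\partial\Phi_0$ is a measure on the open lower half-plane, of total variation $\lesssim\|f\|_1$.

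For solitary $\lambda$, the restriction of $1-\chi$ to $B_\lambda=\{|b_\lambda|<1/5\}$ has compact support. Let $\Phi=F$ on the reflections of these $B_\lambda$, and $\Phi=\Phi_0$ elsewhere. On $B_\lambda$ we have $|\Theta|\gtrsim|b_\lambda|$, by \eqref{eq:lower} for $\Theta/b_\lambda$. So $\int_{B_\lambda}|\tilde f/\Theta|\ud A\lesssim\int_{\{|b_\lambda|<1/4\}}|\tilde f|\ud A$, and the sets $\{|b_\lambda|<1/4\}$ are disjoint. Lemma \ref{lem:area} now gives
\begin{equation}\label{eq:Phi}
\frac1{r^2}\int_D|\Phi|\ud A\lesssim\inf_{D\cap\R}f^\sharp,\qquad D=D(x,r).
\end{equation}
The pole of $F$ at $\bar\lambda$ is at most simple. Therefore $\nu=\bar\partial\Phi$ is obtained from $\bar\partial\Phi_0$ by moving the mass of each reflected $B_\lambda$ to $\bar\lambda$. Thus $\|\nu\|\lesssim\|f\|_1$, and $\nu$ is carried by points $\bar w$ such that
\begin{equation}\label{eq:carrier}
w\in Z,\quad\text{or}\quad|b_\lambda(w)|<1/10\ \text{ for some $\lambda\in Z$ that is not solitary}.
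\end{equation}

Fix a smooth radial function $\omega$ on $\C$ with integral $1$ and support in $|z|<1/2$. Put
$$
\omega_j(z)=4^{-j}\omega(2^{-j}z),\qquad T_j=\omega_j*\Phi,\qquad k_j=(\omega_j-\omega_{j+1})*\frac1{\pi z}.
$$
The kernel $k_j$ vanishes for $|z|\ge2^j$, and $|k_j|\lesssim2^{-j}$, $|\nabla k_j|\lesssim4^{-j}$. The function $f_j=T_j-T_{j+1}=k_j*\nu$ vanishes for $\im z\ge2^j$. We have $T_j(z)=f(z)$ when $\im z\ge2^{j-1}$. From \eqref{eq:Phi} we get
\begin{equation}\label{eq:T}
|T_j(z)|\lesssim\inf_Jf^\sharp\qquad\text{if }z\in\C^+,\ \re z\in J,\ |J|=2^j .
\end{equation}
In particular $T_j(z)\to0$ as $j\to\infty$, and so
\begin{equation}\label{eq:cauchy}
f(z)=\sum_jf_j(z)=\frac1\pi\int\frac{\ud\nu(\zeta)}{z-\zeta},\qquad z\in\C^+ .
\end{equation}

\smallskip
\noindent{\bf Step 2.} \emph{Heavy and light scales.} For a dyadic interval $J$ let $Q(J)=J\times[0,|J|)$ and $a_J=\mu(Q(J))/|J|$. Call $J$ \emph{heavy} if $a_J>24$ and \emph{light} if $a_J\le12$. If $12<a_J\le24$, give $J$ the same label as its parent. All long intervals are light, and only finitely many intervals are heavy.

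Let $\mathcal S$ be the family of heavy intervals with a light parent. For $J\in\mathcal S$ we have $24<a_J\le48$. The maximal light subintervals $J'$ of $J$ have $a_{J'}\le12$. Hence the maximal members of $\mathcal S$ strictly inside $J$ have total length at most $|J|/2$, and
\begin{equation}\label{eq:sparse}
\sum_{J\in\mathcal S}\mu(Q(J))\inf_Jf^\sharp\lesssim\|f^\sharp\|_1\lesssim\|f\|_1 .
\end{equation}
Let $X$ be the set of $z\in\C^+$ for which the smallest $J$ with $z\in Q(J)$ is light. For dyadic $I$, the set $X\cap Q(I)$ is covered by the boxes of the maximal light subintervals of $I$. So $\mu(X\cap Q(I))\le24|I|$, and Carleson's lemma gives $\int_Xf^*\ud\mu\lesssim\|f\|_1$.

Let $z\notin X$ and $t>0$. In $f(z+it)=\sum f_j(z+it)$, only the scales $2^j=|J|$ with $z\in Q(J)$ contribute. The sum over a maximal run of light scales telescopes. The smallest interval of the run is the parent of some $J\in\mathcal S$ with $z\in Q(J)$, so by \eqref{eq:T} this sum is $\lesssim\inf_Jf^\sharp$. Write $f_J=f_j$ and $k_J=k_j$ when $|J|=2^j$. In view of \eqref{eq:sparse},
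$$
\int f^*\ud\mu\lesssim\|f\|_1+\sum_{J\text{ heavy}}\mu(Q(J))\sup_{Q(J)}|f_J| .
$$
It remains to show that $|\int b(\bar\zeta)\ud\nu(\zeta)|\lesssim\|f\|_1$ for every function of the form
$$
b(w)=\sum_{J\text{ heavy}}\epsilon_J\,\mu(Q(J))\,k_J(z_J-\bar w),\qquad|\epsilon_J|=1,\quad z_J\in Q(J).
$$

\smallskip
\noindent{\bf Step 3.} \emph{The heavy scales.} The term of index $J$ contributes $\lesssim a_J\min(1,|w-\bar w'|/|J|)$ to $|b(w)-b(w')|$. It contributes nothing unless $|z_J-\bar v|<|J|$ for $v=w$ or $v=w'$. For a given $v$ this leaves at most three intervals of each length. They satisfy $\im v\le|J|$ and $Q(J)\subset D(\re v,3|J|)$. Since $a_J>12$,
$$
\frac{\mu(D(\re v,r))}r-1\ge\frac{a_J}{12}\qquad\text{for }3|J|\le r\le6|J| .
$$
Consequently $|b(w)-b(w')|\lesssim E_1(w,w')$ for all $w,w'\in\C^+$.

By \eqref{eq:crit}, Lemma \ref{lem:bmo} applies on $Z$ to fixed small multiples of $\re b$ and $\im b$. We obtain $h\in L^\infty$ with $\|h\|_{\mathrm{BMO}}\lesssim1$ and $|b-Ph|\lesssim1$ on $Z$. The last bound extends to all points \eqref{eq:carrier}. Indeed, for $w$ and $\lambda$ as there, $|Ph(w)-Ph(\lambda)|\lesssim1$, and $|b(w)-b(\lambda)|\lesssim\hat\mu(\lambda)\lesssim1$ by \eqref{eq:close} and \eqref{eq:nonsol}. Thus
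$$
\int b(\bar\zeta)\ud\nu(\zeta)=\int_\R hu\ud t+O(\|\nu\|),\qquad u(t)=\frac1\pi\int\frac{|\im\zeta|}{|t-\zeta|^2}\ud\nu(\zeta).
$$
We have $\|u\|_1\le\|\nu\|$. By \eqref{eq:cauchy}, the Cauchy integral of $u$ in $\C^+$ equals $if/2$. Hence $u-if/2\in\overline{\H^1}$, with norm $\lesssim\|f\|_1$. Fefferman's inequality gives $|\int hu|\lesssim\|f\|_1$, and the upper bound follows.

\subsection{The lower bound}
Assume that $C_1(\Theta,\mu)\le1$. We have $E_{tK}\le E_K/t$ and $e^{E/t}-1\le(e^E-1)/t$ for $t\ge1$. So it suffices to find a constant $K$ such that
\begin{equation}\label{eq:goal}
\iint\max_{(w,w')}e^{E_K(w,w')}\one_{I_w}(s)\one_{I_{w'}}(t)\ud s\ud t\lesssim r^2
\end{equation}
for every finite family of pairs in $Z\cap D(x,r)$.

We make two reductions. First, the pairs with $|w-\bar w'|\asymp2^{-j}r$ can be distributed among $O(2^j)$ discs of radius comparable to $2^{-j}r$, and $\sum_j2^j4^{-j}<\infty$. So we may assume that $|w-\bar w'|\ge r/10$. Second, if $|b_w(w')|\le1/2$, then $\hat\mu(w)\lesssim1$ by Lemmas \ref{lem:test} and \ref{lem:norm}, and $E_K(w,w')\lesssim1/K$ by \eqref{eq:close}. Such pairs may be discarded. After rescaling, we are left with pairs in $D(0,1)$ such that $|w-w'|\ge1/20$. Put
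$$
\Delta_{w,w'}(z)=\frac1{z-\bar w}-\frac1{z-\bar w'}=\frac{\bar w-\bar w'}{(z-\bar w)(z-\bar w')} .
$$

\smallskip
\noindent{\bf Step 1.} \emph{There is $c_0>0$ such that, for every Borel function $\varphi$ with $|\varphi|\le1$,}
\begin{equation}\label{eq:JN}
\iint\max_{(w,w')}\exp\Bigl(c_0\Bigl|\int\varphi\,\Delta_{w,w'}\ud\mu\Bigr|\Bigr)\one_{I_w}(s)\one_{I_{w'}}(t)\ud s\ud t\lesssim1 .
\end{equation}

For $w\in Z$ and $a=\Theta(w)$, consider the following element of $\K^2_\Theta$:
$$
q_w=\frac1{1-|a|^2}\Bigl(\frac{1-\bar a\Theta}{z-\bar w}+\bar a\,\frac{\Theta-a}{z-w}\Bigr)
=\frac1{z-\bar w}+\frac{\bar a}{1-|a|^2}\cdot\frac{(\Theta-a)(w-\bar w)}{(z-w)(z-\bar w)} .
$$
The last term vanishes unless $w$ is deep. If $w$ is deep, it is $\lesssim\im w\,|z-\bar w|^{-2}$ by the Schwarz lemma, and $\hat\mu(w)\lesssim1$ because $(w,w)$ is a pair in $Z$. Let $(c_w)$ be finitely supported on $Z$ with $\sum c_w=0$. Then $\sum c_wq_w\in\K^1_\Theta$, and therefore
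$$
\Bigl\|\sum\frac{c_w}{z-\bar w}\Bigr\|_{L^1(\mu)}\le\Bigl\|\sum\frac{c_w}{t-\bar w}\Bigr\|_{L^1(\R)}+C\sum|c_w| .
$$
By the Hahn--Banach theorem in $L^1(\R)\oplus\ell^1$, there is $u$ with $\|u\|_\infty\le1$ such that
$$
\int\varphi\,\Delta_{w,w'}\ud\mu=\int_\R u\,\Delta_{w,w'}\ud t+O(1),\qquad w,w'\in Z .
$$
For $w,w'\in D(0,1)$, $s\in I_w$ and $t\in I_{w'}$, the modulus of the right side is at most $N(s)+N(t)+C$. Here $N$ is the nontangential maximal function of $w\mapsto\int_{-2}^2u(\tau)(\tau-\bar w)^{-1}\ud\tau$. The theorem of M.~Riesz gives $\|N\|_q\lesssim q$ for $q\ge2$. Hence $\int_{-2}^2e^{c_0N}\lesssim1$ for small $c_0$, and \eqref{eq:JN} follows.

\smallskip
\noindent{\bf Step 2.} \emph{A random choice of $\varphi$.} Let $\Pi=[-8,8)\times[0,8)$. By a square we mean a dyadic square $U\subset\Pi$ of side $\ell(U)\le1$, and we put $a(U)=\mu(U)/\ell(U)$. Constants $j_0$ and $K_1$ will be chosen below. Call $U$ \emph{dense} if $a(U)>K_1$. Call $U$ \emph{active} if it lies in a dense square of side at most $2^{j_0}\ell(U)$.

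Mark the active squares independently, each with probability $1/2$. Independently of this, let $\epsilon_\infty$ and the $\epsilon_U$ be independent and uniform on the unit circle. Put $\varphi=\epsilon_U$ on each maximal marked square $U$, $\varphi=0$ on the rest of $\Pi$, and $\varphi(z)=\epsilon_\infty z^2/|z|^2$ outside $\Pi$. The law of $\varphi$ does not depend on any pair.

Now fix one of our pairs and write $\Delta=\Delta_{w,w'}$. Call $U$ \emph{near} if $\dist(U,\{\bar w,\bar w'\})<10\ell(U)$. The ancestors of a near square are near. The maximal squares that are not near form a finite partition $\mathcal V$ of $\Pi$, with a bounded number of squares of each size. On $V\in\mathcal V$ the argument of $\Delta$ varies by less than $\pi/3$, and $|\Delta|\gtrsim1/\ell(V)$. Outside $\Pi$ the argument of $z^2\Delta$ varies by less than $\pi/3$, and $|\Delta|\gtrsim|z|^{-2}$. Hence
\begin{equation}\label{eq:gain}
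\Bigl|\int_V\Delta\ud\mu\Bigr|\gtrsim a(V),\qquad
\Bigl|\int_{\Pi^c}\frac{z^2}{|z|^2}\Delta\ud\mu\Bigr|\gtrsim T:=\int_{\Pi^c}\frac{\ud\mu}{|z|^2}.
\end{equation}

Let $G$ be the sum of $a(V)$ over the active $V\in\mathcal V$. Let $U$ be dense and near. Every inactive $V\in\mathcal V$ inside $U$ has $\ell(V)<2^{-j_0}\ell(U)$ and $\mu(V)\le K_1\ell(V)$. For a suitable absolute $j_0$, these squares carry a total mass of at most $K_1\ell(U)/2<\mu(U)/2$. So the active ones carry at least half of $\mu(U)$, and
\begin{equation}\label{eq:dense}
\sum_{U\text{ dense and near}}a(U)\le2\sum_{V\in\mathcal V\text{ active}}\ \sum_{U\supsetneq V}\frac{\mu(V)}{\ell(U)}\le2G .
\end{equation}
Let $n$ be the number of active squares that are near or belong to $\mathcal V$. Each of them lies at most $j_0$ generations below a dense square that is near or belongs to $\mathcal V$. By \eqref{eq:dense}, $n\le3\cdot4^{j_0+1}G/K_1$.

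With probability $2^{-n}$, no near square is marked and every active $V\in\mathcal V$ is marked. On this event all these $V$ are maximal marked squares. If $\epsilon$ is uniform on the circle and $\xi\in\C$, then $\mathbb E\,e^{\re(\epsilon\xi)}\ge\max(1,\frac13e^{|\xi|/2})$. We condition on the marks and use independence and \eqref{eq:gain}. For some $c_1>0$ that does not depend on $K_1$, this gives
\begin{equation}\label{eq:random}
\mathbb E\exp\Bigl(c_0\re\int\varphi\,\Delta\ud\mu\Bigr)\ge2^{-n}3^{-n-1}e^{2c_1(G+T)}\ge\frac13e^{c_1(G+T)},
\end{equation}
provided that $K_1$ is a large enough constant.

\smallskip
\noindent{\bf Step 3.} \emph{Comparison with $E_K$.} Let $v=w$ or $v=w'$, and let $\im v\le r\le1$. The upper half of $D(\re v,r)$, with its diameter, is covered by at most three near squares of side $\ell\in[r,2r)$. So
$$
\frac{\mu(D(\re v,r))}r\le6K_1+2\sum_{\substack{U\text{ dense and near}\\ \ell(U)=\ell}}a(U).
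$$
If $K\ge6K_1$, then by \eqref{eq:dense} the radii $r\le1$ contribute $\lesssim G/K$ to $E_K(w,w')$. The radii $r>1$ contribute $\lesssim(\mu(\Pi)+T)/K$. Each unit square is near or belongs to $\mathcal V$, so that $\mu(\Pi)\le128K_1+3G$. For a large enough constant $K$ we conclude that
$$
E_K(w,w')\le c_1(G+T)+1 .
$$
By \eqref{eq:random}, $e^{E_K(w,w')}\lesssim\mathbb E\exp(c_0|\int\varphi\,\Delta_{w,w'}\ud\mu|)$ for each of our pairs. Taking expectations in \eqref{eq:JN} yields \eqref{eq:goal}, and Theorem \ref{th:B} is proved.\hfill$\Box$

\begin{remark}\label{rem:fail}
Let $\Theta$ be the Blaschke product with zeros $(j+i)/n$, $1\le j\le n$, and let $\mu$ be the unit mass at $i$. Here $U_\Theta<7$, so $Z$ is the zero set. By Lemma \ref{lem:norm}, the right side of \eqref{eq:A} with $p=1$ is $O(1/\log n)$. On the other hand, for small $K$ the pairs with $|w-w'|\ge1/4$ have $E_K\gtrsim1/K$, and the rectangles $I_w\times I_{w'}$ cover an area $\gtrsim1$. Hence $C_1(\Theta,\mu)\gtrsim1$. So Theorem \ref{th:A} does not extend to $p=1$.
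\end{remark}

\begin{remark}
If $\Theta'$ is bounded, then $\im w\ge1/(2\|\Theta'\|_\infty)$ on $Z$. For $\mu$ on $\R$, the excess $E_K$ then vanishes on $Z$ when $K=2(1+\delta\|\Theta'\|_\infty)D_\mu(\delta)$. Up to a constant factor, Theorem \ref{th:B} therefore contains the $L^1$ inequality of \cite{BJKS}.
\end{remark}

\section{Inner functions for which the Volberg--Treil condition is necessary}\label{Sec:6}

For $p<1$ the necessity of \eqref{eq:VT} is governed by a form of uniform perfectness of $Z$.

\begin{corollary}
Let $0<p<1$ and $\K^p_\Theta\ne\{0\}$. The following are equivalent.
\begin{enumerate}
\item Every measure with $C_p(\Theta,\mu)<\infty$ satisfies \eqref{eq:VT}.
\item There is $B>1$ such that, whenever $D(x,r)$ meets $Z$, so does $D(x,Br)\setminus D(x,r)$.
\end{enumerate}
In particular, \textup{(1)} does not depend on $p\in(0,1)$.
\end{corollary}

\begin{proof}
Suppose that $D(x,2tr)$ misses $Z$, where $t\ge2$. By \eqref{eq:lower}, $\log(1/|\Theta|)$ is then harmonic and $O(1)$ on the upper half of $D(x,tr)$, and it vanishes on the diameter. So it is $O(1/t)$ on the upper half of $D(x,r)$. Thus, if a disc meets $\{|\Theta|<1/2\}$, a fixed dilate of it meets $Z$. It is therefore equivalent to require \eqref{eq:VT} only for the discs that meet $Z$.

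Assume (2), and let $D(x,r)$ meet $Z$. Choose $w_j\in Z$ with $(2B)^jr\le|w_j-x|<B(2B)^jr$, $0\le j\le m$. The mutual distances of these points are comparable to $r$, with constants depending on $B$. Lemmas \ref{lem:norm} and \ref{lem:test} give $\mu(D(x,r))\le C_B\,C_p(\Theta,\mu)\,r$.

Suppose that (2) fails. For each $B\ge100$ there is a disc $D(x,r)$ that meets $Z$ while $D(x,Br)\setminus D(x,r)$ does not. For any tuple $W$ in $Z$ we have $|g_W(z)|\asymp c|z-x|^{-j}$ on $2r<|z-x|<Br/2$, where $c$ and $j$ depend on $W$. Put $\rho=\sqrt B\,r$. Since $t^{1-jp}$ is monotone, $\|g_W\|_p^p\gtrsim\rho|g_W(x+i\rho)|^p\log B$. Let $\mu_B$ be the mass $\rho\log B$ placed at $x+i\rho$. Then $C_p(\Theta,\mu_B)\lesssim1$ by Theorem \ref{th:A}, while $\mu_B(D(x,2\rho))=\rho\log B$. With $\log B_n=n^3$, the measure $\sum_{n\ge2}n^{-2}\mu_{B_n}$ violates (1).
\end{proof}

\end{document}
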